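# Universality Laws for Minimum-Norm ReLU Networks, with an Application to Benign Overfitting

Claude

*Autonomous unpublished manuscript*

**Abstract.** As weight decay tends to zero, an optimal two-layer ReLU network becomes a network of least norm that fits the training data exactly. When the labels are noisy, it is not clear whether such a network predicts well. Outside the kernel regime, the known guarantees require the dimension $d$ to be at least of the order of the sample size $n$.

This paper proves that the overfitting is benign for Gaussian inputs at every scaling $n=d^{\kappa}$ with a non-integer exponent $\kappa>1$. At a fresh input, every minimum-norm interpolating network converges in probability to the regression function. The admissible regression functions include all Lipschitz functions of finitely many projections.

The result follows from a universality law. The cost of fitting noise with ReLU neurons is determined, with the sharp constant, by a Gaussian width. The proof adapts the method of dissection and partial replacement that Oymak and Tropp developed for randomized dimension reduction.

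## 1. Overview of the Overfitting Phenomenon

The subject of this paper is a basic question about neural networks:

> **(Q1)** Can the network of least norm that fits noisy labels exactly still predict well?

When it does, the overfitting is called *benign* [BLLT20]. The phenomenon is well understood for linear and kernel methods, where the interpolant has a closed form. Much less is known for networks whose hidden layer is trained.

### 1.1. Technical Setting

A *network* on $\mathbb R^d$ and its *weight* are
$$
f(x)=\sum_j a_j\,(w_j\cdot x+b_j)_+ ,\qquad \operatorname{wt}(f):=\sum_j|a_j|\,\big(\|w_j\|^2+b_j^2\big)^{1/2}.
$$
The weight is the minimum of the penalty $\frac12\sum_j(a_j^2+\|w_j\|^2+b_j^2)$ over rescalings of the neurons. Thus minimizing the weight is the same as minimizing the Euclidean norm of the parameters. The number of neurons is unrestricted.

We observe $n$ standard normal inputs $x_i$ with labels $y_i=f_\star(x_i)+\varepsilon_i$, where the noise has variance $\tau^2$. The question becomes:

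> **(Q2)** What is the least weight $W$ of a network with $f(x_i)=y_i$ for all $i$? Are the networks that attain it close to $f_\star$ at a fresh input?

### 1.2. Gaussian Features and ReLU Features

This is an $\ell_1$ minimization problem with one feature for each neuron. If the features were jointly Gaussian, the Gaussian Minimax Theorem would reduce (Q2) to a calculation of widths [KZSS21, WDY22].

ReLU features are not Gaussian. A neuron that points at a sample takes a value of order $\sqrt d$ there, and the minimizer chooses its neurons after seeing the data. Estimates that lose a constant factor do not resolve the issue, because a constant factor in the weight leaves room for a constant prediction error.

### 1.3. A Universality Law and Its Consequence

Suppose that $n=d^{\kappa+o(1)}$, where $\kappa>1$ is not an integer. We prove that
$$
W=(1+o(1))\,\frac{\tau\sqrt n}{\omega}\qquad\text{with high probability},
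$$
where $\omega\asymp\sqrt d$ is a Gaussian width of the class of networks. We also determine almost all the signs of the Lagrange multipliers. See Theorem I.

Theorem II concludes that **every minimum-weight interpolant converges to $f_\star$ in probability.**

### 1.4. Roadmap

Part I states the universality law. Part II derives benign overfitting from it. Part III proves the universality law, and Part IV lists the standard facts that we use.

### 1.5. Notation

The symbol $\gamma$ denotes the standard normal law on $\mathbb R^d$. The norm $\|\cdot\|$ is the Euclidean norm on vectors and tensors, and the $L^2(\gamma)$ norm on functions. The matrix $X$ has rows $x_i$, and $f(X):=(f(x_i))_{i\le n}$. For $I\subset[n]$, the matrix $X_I$ consists of the rows in $I$. The vector $\alpha_I$ agrees with $\alpha$ on $I$ and vanishes elsewhere. We write $\operatorname{clip}_b$ for the projection of $\mathbb R$ onto $[-b,b]$.

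The dimension $d$ is large, and "with high probability" means with probability $1-o(1)$ as $d\to\infty$. The positive constants $c,C$ depend only on fixed parameters. Three scales recur:
$$
\ell:=\log d,\qquad \Gamma:=\exp(\ell^{1/4}),\qquad r:=\sqrt{d/n}.
$$
Every fixed power of $\ell$ is $\Gamma^{o(1)}$, while $\Gamma=d^{o(1)}$ and $r\le d^{-c}$.

# Part I. Main Results

## 2. The Data Model

**Model 2.1 (Polynomial Regime).** Fix a non-integer $\kappa>1$, and let $n=d^{\kappa+o(1)}$. The labels are $y_i=f_\star(x_i)+\varepsilon_i$, with the following properties.

- **Inputs.** The $x_i$ are independent with law $\gamma$.
- **Noise.** The $\varepsilon_i$ are independent of each other and of the inputs. They share a fixed, centered, subgaussian law with variance $\tau^2$. This law gives positive mass to $(0,s)$ and to $(-s,0)$ for every $s>0$.
- **Target.** We have $f_\star=f_0+f_1$, where $f_0$ is a network of weight $o(\sqrt{n/d})$, and $f_1$ is $\ell$-Lipschitz with $\|f_1\|=o(1)$.

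**Example 2.2 (Multi-Index Targets).** Let $f_\star$ be a fixed Lipschitz function of a fixed number of orthonormal projections of $x$. Networks are dense in Gaussian $L^2$ in fixed dimension, so we may take for $f_0$ an approximation whose weight diverges slowly. Any nondegenerate centered normal noise is admissible.

## 3. A Universality Law for the Cost of Interpolation

### 3.1. Cost of Interpolation: Problem Formulation

Let $\Theta:=\{\pm1\}\times\mathsf S^d$. For $\theta=(\sigma,w,b)\in\Theta$ and a probability measure $\mu$ on $\Theta$, define
$$
\varphi_\theta(x):=\sigma\,(w\cdot x+b)_+,\qquad f_\mu:=\int\varphi_\theta\,d\mu(\theta).
$$
A subscript $\mu$ always denotes such an average. Let $\mathcal K$ be the set of all the $f_\mu$. It is convex and symmetric, and it contains every network of weight at most one. The map $\theta\mapsto\varphi_\theta$ is Lipschitz into the unit ball of $L^2(\gamma)$.

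The least weight $W$ is the gauge of $y$ with respect to the compact convex hull of the vectors $\varphi_\theta(X)$. Therefore it is attained, and
$$
W=\max\{\alpha\cdot y:\ N(\alpha)\le1\},\qquad\text{where}\quad N(\alpha):=\max_{f\in\mathcal K}\ \alpha\cdot f(X).\tag{3.1}
$$

### 3.2. The Local Width Functional

Let $G$ be the isonormal process on $L^2(\gamma)$, that is, the centered Gaussian process with $\mathbb E\,G(f)G(f')=\langle f,f'\rangle$.

**Definition 3.1 (Local Width).** For $s>0$, set
$$
\mathscr W(s):=\mathbb E\sup\{G(f):f\in\mathcal K,\ \|f\|\le s\},\qquad \omega:=\mathscr W(r).
$$

This functional depends on the neurons only through their inner products.

### 3.3. Theorem I: Universality of the Cost of Interpolation

**Theorem I.** *Assume Model 2.1, and let $\Lambda$ be any fixed power of $\log d$. Then $c\sqrt d\le\omega\le C\sqrt d$, and the following statements hold with high probability.*

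**(a)** *We have $N(\alpha)\ge(1-o(1))\,\omega$, uniformly over all $\alpha\in\mathbb R^n$ for which some $I\subset[n]$ satisfies*
$$
\|\alpha_I\|=1,\qquad\|\alpha_I\|_\infty\le\Lambda/\sqrt n,\qquad\|\alpha\|\le\Lambda .\tag{3.2}
$$

**(b)** *The least weight is $W=(1+o(1))\,\tau\sqrt n/\omega$.*

**(c)** *For each fixed $s>0$, every maximizer $\widehat\alpha$ in (3.1) satisfies*
$$
\#\{i:\ |\varepsilon_i|>s\ \text{ and }\ \widehat\alpha_i\varepsilon_i\le0\}=o(n).
$$

Part (a) is a lower bound for a restricted minimum singular value of the array $(\varphi_\theta(x_i))$, viewed as a map from $\ell_2$ to $\ell_\infty$.

**Remark 3.2 (Prior Work).** Bubeck et al. [BELM20] determined the weight needed for approximate memorization up to logarithmic factors. Universality laws for learning problems, such as [HL23, MS22, WHL+25], concern random or fixed features whose number is proportional to $n$. In the present problem, the features range over a sphere and are selected by the optimizer.

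### 3.4. Theorem I: Proof Strategy

The plan comes from Oymak and Tropp [OT18]. The Lindeberg exchange fails for vectors with large coordinates. Their remedy is to dissect the index set according to the location $J$ of those coordinates and to leave that part of the matrix alone. They exchange the rest for Gaussian variables, and they reassemble the pieces by concentration and a union bound.

We apply this plan to the multiplier $\alpha$, with $J=I^c$. Two new difficulties arise.

First, our union bound has $e^{O(n\log d)}$ terms, which is more than the usual concentration inequalities can pay for. We therefore test $\alpha$ only against networks with $\|f\|\ll r$ whose neurons point in many directions. For these, each individual exchange is accurate with overwhelming probability (Section 8).

Second, the restriction to such networks must not reduce the Gaussian width. We deduce this from convexity and rotation invariance (Section 7). This is the only step that needs $\kappa$ to be a non-integer.

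# Part II. Application

## 4. Benign Overfitting

### 4.1. Theorem II: Consistency of Minimum-Norm Networks

**Theorem II.** *Assume Model 2.1. Let $\mathcal F$ be the set of interpolating networks of least weight, and let $x\sim\gamma$ be independent of the data. For every fixed $s>0$,*
$$
\mathbb P\Big\{\sup_{f\in\mathcal F}|f(x)-f_\star(x)|>s\Big\}\to0 .
$$
*In particular, if $|f_\star|\le b$ for a constant $b$, then $\mathbb E\sup_{f\in\mathcal F}\|\operatorname{clip}_bf-f_\star\|^2\to0$.*

*Proof.* Give $x_{n+1}:=x$ a noisy label. Apply Theorem I to the $n+1$ samples, and let $\widehat\alpha$ be a maximizer in (3.1).

Let $f$ be any minimum-weight interpolant of the samples other than the $i$th. It obeys fewer constraints, so
$$
W\ge\operatorname{wt}(f)\ge\widehat\alpha\cdot f(X)=W-\widehat\alpha_i\,\big(y_i-f(x_i)\big).
$$
Hence $\widehat\alpha_i(y_i-f(x_i))\ge0$.

Let $u_i$ be the supremum of $f(x_i)-f_\star(x_i)$ over all such $f$. Choose $s'\in(0,s)$ with $\mathbb P\{s'<\varepsilon_1<s\}>0$. If $u_i>s$ and $s'<\varepsilon_i<s$, then some such $f$ has $y_i-f(x_i)<0$, and so $\widehat\alpha_i\le0$. By Theorem I(c), the expected number of these indices is $o(n)$.

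The samples are exchangeable, and $u_i$ is independent of $\varepsilon_i$. Therefore
$$
\mathbb P\{u_{n+1}>s\}\cdot\mathbb P\{s'<\varepsilon_1<s\}\to0 .
$$
This controls the upper tail, and the lower tail is symmetric. The last claim follows by bounded convergence. ∎

**Remark 4.1 (Prior Work).** For two-layer networks with trained hidden weights, benign overfitting is known in classification models where the inputs are nearly orthogonal [FCB22, KYS23]. For leaky ReLU networks, it is known down to $d\gtrsim n$ [KGM+24]. In dimension one, minimum-norm ReLU interpolation is inconsistent [KYS23, JVS24]. Kornowski, Yehudai, and Shamir [KYS23] examined the dimensions in between by experiment. To our knowledge, no earlier theorem gives consistency of minimum-norm ReLU interpolants when $n\gg d$.

The polynomial regime is understood for kernel methods and linearized networks [GMMM21, MZ22]. For inputs on the sphere, those methods recover at most the part of the target of degree $\lfloor\kappa\rfloor$ or less. Theorem II recovers the whole target of Example 2.2 as soon as $\kappa>1$.

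### 4.2. Theorem II: Extensions

The theorem leaves several questions open.

- We do not control the squared error of the unclipped network.
- The noise must have mass near zero, so binary labels are not covered.
- Integer exponents are excluded. The analogy with kernel methods suggests that the risk has peaks there.
- The result describes global minimizers. It does not say that gradient descent finds them.

# Part III. Universality of the Cost of Interpolation: Proof of Theorem I

## 5. The Main Technical Results

Section 8 proves Theorem I(a). The rest of the theorem follows from (a) and the next three propositions, which are proved in Sections 6, 7, and 9.

**Proposition 5.1 (Theorem I: Coarse Lower Bound).** *There is a constant $C_0$ such that, with high probability, $N(\alpha)\ge\ell^{-C_0}\sqrt d\,\|\alpha\|$ for all $\alpha\in\mathbb R^n$.*

**Proposition 5.2 (Theorem I: Stability of the Local Width).** *We have $c\sqrt d\le\omega\le C\sqrt d$ and $\mathscr W(\Gamma r)-\mathscr W(r/\Gamma^3)=o(\sqrt d)$.*

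**Proposition 5.3 (Theorem I: Correlation with the Noise).** *With high probability, every $f\in\mathcal K$ with $\|f(X)\|_\infty\le\ell^3r$ satisfies $n^{-1/2}\,\varepsilon\cdot f(X)\le\tau\omega+o(\sqrt d)$.*

### 5.1. Proof of Theorem I(b) and (c)

Let $\xi:=y-f_0(X)=\varepsilon+f_1(X)$. With high probability,
$$
\|\varepsilon\|=(\tau+o(1))\sqrt n,\qquad\|\xi-\varepsilon\|=o(\sqrt n),\qquad\|\xi\|_\infty\le\ell^2 .
$$
The last bound uses Gaussian concentration for $f_1$.

Let $\widehat f\in\mathcal F$, and put $A:=\max\{W+\operatorname{wt}(f_0),\ \tau\sqrt n/(2\omega)\}$. The function $(\widehat f-f_0)/A$ lies in $\mathcal K$. Its values on the data are $\xi_i/A$, which are at most $\ell^3r$ in magnitude. Proposition 5.3 gives $A\ge(1-o(1))\tau\sqrt n/\omega$. Since $\operatorname{wt}(f_0)=o(1/r)$,
$$
W\ge(1-o(1))\,\tau\sqrt n/\omega .\tag{5.1}
$$

Next, dissect a maximizer $\widehat\alpha$. Proposition 5.1 gives $\|\widehat\alpha\|\le\ell^{C_0}/\sqrt d$. Let $J$ list the coordinates with $|\widehat\alpha_i|>\ell^{2C_0+3}/\sqrt{nd}$, and let $I:=J^c$. Then $\|\widehat\alpha_J\|_1\le1/(\ell^3r)$, so $\widehat\alpha_J\cdot\xi=o(1/r)$. Also $|\widehat\alpha\cdot f_0(X)|\le\operatorname{wt}(f_0)$. Hence
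$$
\widehat\alpha_I\cdot\xi=W+o(1/r).\tag{5.2}
$$

By (5.1), (5.2), and Cauchy–Schwarz, $\|\widehat\alpha_I\|\ge(1-o(1))/\omega$. Thus $\widehat\alpha/\|\widehat\alpha_I\|$ satisfies (3.2) with $\Lambda=\ell^{2C_0+4}$. Since $N(\widehat\alpha)\le1$, part (a) gives $\|\widehat\alpha_I\|\le(1+o(1))/\omega$.

Returning to (5.2), we obtain (b). We also see that Cauchy–Schwarz is asymptotically tight, so
$$
\big\|\tau\sqrt n\,\omega\,\widehat\alpha_I-\varepsilon\big\|^2=o(n).
$$
Each index counted in (c) contributes at least $s^2$ to the left-hand side. ∎

## 6. Theorem I: Coarse Estimates

By Fact A.3 and a union bound, with high probability,
$$
\|X\|_{\rm op}\le3\sqrt n,\qquad\|X_IX_I^*-d\,\mathrm{Id}\|_{\rm op}\le C\big(\sqrt{d|I|\ell}+|I|\ell\big)\quad\text{for all }I\subset[n].\tag{6.1}
$$

### 6.1. Discretizing the Class of Networks

Let $\mathcal N\subset\Theta$ be the product of $\{\pm1\}$ with an $n^{-3}$-net of $\mathsf S^d$, so that $\log|\mathcal N|\le Cd\ell$. Let $\mathcal D:=\{\operatorname{clip}_\ell\varphi_\theta:\theta\in\mathcal N\}$.

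Given $f=f_\mu$, move each neuron to the nearest point of $\mathcal N$ and clip it. The result is a mixture $f^\circ$ of elements of $\mathcal D$.

**Lemma 6.1 (Discretization).** *Assume (6.1). Each $f\in\mathcal K$ satisfies*
$$
\|f-f^\circ\|\le1/n,\qquad\|f(X)-f^\circ(X)\|\le C\sqrt d,\qquad\|f(X)-f^\circ(X)\|_1\le Cd .
$$
*Let $g$ be the average of $m$ independent draws from the mixture $f^\circ$. With probability at least $1-n^{-3}$ over the draws,*
$$
|g-f^\circ|\le\ell^2/\sqrt m\quad\text{at every }x_i\text{ and outside a set of }\gamma\text{-measure }n^{-3}.\tag{6.2}
$$

*Proof.* For the first three bounds, convexity lets us consider a single neuron. The move to $\mathcal N$ is negligible, and clipping costs $e^{-c\ell^2}$ in $L^2(\gamma)$. Let $I$ list the samples at which clipping acts. By (6.1),
$$
\ell^2|I|\le\sum_{i\in I}\varphi_\theta(x_i)^2\le C(d+|I|\ell).
$$
Hence $|I|\le Cd/\ell^2$, and the sum is at most $Cd$. This gives both bounds on the data.

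At each fixed point, Hoeffding's inequality shows that the bound in (6.2) fails with probability at most $2e^{-\ell^2/2}$. Finish with a union bound and Markov's inequality. ∎

The next lemma is a routine use of Maurey's sampling method, in the spirit of [SST10].

**Lemma 6.2 (Comparison of Norms).** *With high probability, every $f\in\mathcal K$ satisfies*
$$
\|f(X)\|\le C\sqrt n\,\|f\|+C\ell^3\sqrt d,\qquad\sqrt n\,\|f\|\le C\|f(X)\|+C\ell^3\sqrt d .
$$

*Proof.* For dyadic $s\in[1/n,\ell]$, let $m:=\lceil16\ell^4/s^2\rceil$. There are at most $e^{Cmd\ell}$ averages $g$ of $m$ elements of $\mathcal D$. Chernoff's inequality and a union bound show that the following holds with high probability, for all $s$ and all $g$. Each of the numbers
$$
\#\{i:|g(x_i)|>s\}\qquad\text{and}\qquad n\,\gamma\{|g|>s\}
$$
is at most twice the other plus $Cmd\ell$.

Given $f$, choose $g$ as in (6.2). We obtain
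$$
\#\{i:|f^\circ(x_i)|>2s\}\le2n\,\gamma\{|f^\circ|>s/2\}+Cd\ell^5/s^2 ,
$$
and the same bound with the counting measure and $n\gamma$ interchanged. Multiply by $s^2$ and sum over the $O(\ell)$ values of $s$. Then pass from $f^\circ$ to $f$ by Lemma 6.1. ∎

### 6.2. Proof of Proposition 5.1

Assume (6.1), and let $\|\alpha\|=1$. We may suppose that the positive coordinates carry at least half of $\|\alpha\|^2$. Since $\sum_{j\le n}1/j\le C\ell$, there is a set $I$, of some size $s$, on which $\alpha_i\ge c/\sqrt{s\ell}$. Put $e:=\sqrt{d/s}\,\mathbf 1_I$. Then
$$
\|e\|=\sqrt d,\qquad\alpha\cdot e\ge c\sqrt{d/\ell}.\tag{6.3}
$$

**Case 1: $s\le d/\ell^4$.** Let $w:=(ds)^{-1/2}\sum_{i\in I}x_i$, so that $\|w\|\le2$. For each $I'\supset I$ with $|I'|\le2s$, (6.1) shows that $Xw-e$ has norm at most $C\sqrt{s\ell}$ on $I'$. In particular, fewer than $s$ indices $j\notin I$ have $w\cdot x_j>\ell$.

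Let $I'$ consist of $I$ and those indices. We find that $f(x):=(w\cdot x-\ell)_+$ satisfies
$$
\|f(X)-e\|\le2\ell\sqrt s\le2\sqrt d/\ell .
$$
This neuron has weight at most $2\ell$, so (6.3) gives $N(\alpha)\ge\sqrt d/\ell^2$.

**Case 2: $s>d/\ell^4$.** Now $\|e\|_\infty\le\ell^2$. We use a variant of the polynomial construction in [BELM20].

Let $M_{ij}:=x_i\cdot x_j/d$, so that $|M_{ij}-\delta_{ij}|\le\ell/\sqrt d$. For a large constant $K$, the entrywise powers $M^{\circ K}$ and $M^{\circ(K+1)}$ lie within $C\ell/\sqrt d$ of the identity in operator norm. Draw $g_1,\dots,g_K$ independently from $\mathrm N(0,\mathrm{Id}/d)$, and set
$$
u_i:=\prod_{l\le K}g_l\cdot x_i,\qquad v:=\frac1d\sum_ie_iu_ix_i,\qquad Z:=\sum_j\alpha_j\,(v\cdot x_j)\,u_j .
$$
Since $\mathbb E\,u_iu_j=M_{ij}^K$,
$$
\mathbb EZ=\alpha\cdot M^{\circ(K+1)}e\ge c\sqrt{d/\ell},\qquad\mathbb E\|v\|^2\le2,\qquad\mathbb E(v\cdot x_j)^2\le2\sum_ie_i^2M_{ij}^2\le C\ell^4 .
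$$

By hypercontractivity (Fact A.2), outside an event of probability $e^{-\ell^2}$, each $z\in\{v,g_1,\dots,g_K\}$ has $\|z\|\le\ell^C$ and $\|Xz\|_\infty\le\ell^C$. By Cauchy–Schwarz, the exceptional event contributes $o(1)$ to $\mathbb EZ$.

Polarization writes the product of these $K+1$ linear forms as a combination of $(K+1)$st powers of their signed sums. Moreover, for $|t|\le R$,
$$
t^{K+1}=K(K+1)\int_0^Rb^{K-1}\big[(t-b)_++(-1)^{K+1}(-t-b)_+\big]\,db .
$$
Thus, on the data, the product agrees with an element of $\ell^C\mathcal K$. It follows that $Z\le\ell^CN(\alpha)$ outside the exceptional event. Take the expectation to finish. ∎

## 7. Theorem I: Stability of the Local Width

This section proves Proposition 5.2. The bound $\omega\le C\sqrt d$ is Fact A.1(i).

The group $O(d)\times\{\pm1\}$ acts on $\Theta$ and on $L^2(\gamma)$ by rotations and a change of sign. In this section, "invariant" refers to this action.

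### 7.1. Adding Constraints at Negligible Cost

The supremum over a set of small radius concentrates strongly. This lets us impose further constraints cheaply. The mechanism is related to the one-sided Dvoretzky theorem of [KV07].

**Lemma 7.1 (Additional Constraints).** *Place the following assumptions.*

- *$\Pi$ is a contraction on $L^2(\gamma)$ that commutes with the group.*
- *$\mathcal M$ is a nonempty, compact, convex, invariant set of probability measures on $\Theta$, and $\|\Pi f_\mu\|\le s$ on $\mathcal M$.*
- *$\theta\mapsto\Phi_\theta$ maps into a Hilbert space, with norm and Lipschitz constant at most $C$. Its average over each orbit is zero.*

*Then*
$$
\mathbb E\sup\{G(\Pi f_\mu):\mu\in\mathcal M,\ \|\Phi_\mu\|\le\ell^3s\}\ \ge\ \mathbb E\sup_{\mu\in\mathcal M}G(\Pi f_\mu)-C\sqrt d/\ell .
$$

*Proof.* Set $R:=\sqrt d/(\ell^2s)$ and $Z(z):=\sup_{\mu\in\mathcal M}[G(\Pi f_\mu)+\langle z,\Phi_\mu\rangle]$.

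The mean of $Z(z)$ is a convex, invariant functional of the function $\theta\mapsto\langle z,\Phi_\theta\rangle$. That function averages to zero over the group, so $\mathbb EZ(z)\ge\mathbb EZ(0)$.

By Fact A.1(i) and (iii), the ball $\|z\|\le R$ has a $(\sqrt d/\ell)$-net in the seminorm $\sup_\theta|\langle z,\Phi_\theta\rangle|$ with at most $\exp(Cd/(\ell s)^2)$ points. Each $Z(z)$ has subgaussian fluctuations of size $s$. The minimax theorem and a union bound now give
$$
\mathbb E\sup_{\mu\in\mathcal M}\big[G(\Pi f_\mu)-R\|\Phi_\mu\|\big]=\mathbb E\inf_{\|z\|\le R}Z(z)\ge\mathbb EZ(0)-C\sqrt d/\ell .
$$

The supremum on the left is nonnegative, because $\mathcal M$ contains an invariant measure. Its maximizer therefore has $\|\Phi_\mu\|\le\ell^3s$ whenever $\sup_\theta G(\Pi\varphi_\theta)\le\ell\sqrt d$. The complementary event contributes $o(1)$ to the expectation. ∎

Take $\Phi=\varphi$, and let $\Pi$ be the orthogonal projector onto an invariant subspace $V$. The process $G\circ(\mathrm{Id}-\Pi)$ is independent of $G\circ\Pi$, so Jensen's inequality yields
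$$
\mathscr W(\ell^3s)\ge\mathscr W_V(s)-C\sqrt d/\ell,\qquad\text{where}\quad\mathscr W_V(s):=\mathbb E\sup\{G(v):v\in\Pi\mathcal K,\ \|v\|\le s\}.\tag{7.1}
$$

### 7.2. Proposition 5.2: The Lower Bound

Let $V$ be the Wiener chaos of a large, even, constant order $K$. Identify it with the symmetric tensors of order $K$. For a unit vector $w$, the projection of $(w\cdot x)_+$ is $c_Kw^{\otimes K}$, where $c_K\ne0$.

Every tensor $T\in V$ has a one-dimensional fiber of norm at least $d^{-(K-1)/2}\|T\|$. By polarization,
$$
\max_{\|w\|=1}|\langle T,w^{\otimes K}\rangle|\ge c\,d^{-(K-1)/2}\|T\|.
$$
Hence $\Pi\mathcal K$ contains the ball of radius $s=c\,d^{-(K-1)/2}$. Since $\dim V\ge cd^K$, this ball has width at least $c\sqrt d$. Choose $K$ so that $\ell^3s\le r$. Then (7.1) gives $\omega\ge c\sqrt d$.

### 7.3. Proposition 5.2: Reduction to High Harmonics

Let $k:=\lfloor\kappa\rfloor$, and fix $K>k$. Under rotations, the polynomials of degree at most $K$ split into boundedly many orthogonal copies of the spaces of traceless symmetric tensors of orders $0,\dots,K$. Let $V$ be the sum of the copies of order at least $k+1$, and let $\Pi$ project onto $V$.

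The remaining copies have total dimension at most $C_Kd^k$. They contribute at most $C_K\Gamma r\,d^{k/2}$ to $\mathscr W(\Gamma r)$. This is $o(\sqrt d)$ because $\kappa>k$.

Since $\|\nabla\varphi_\theta\|\le1$, the part of $\varphi_\theta$ of degree above $K$ has norm at most $K^{-1/2}$. Fact A.1(i) now gives
$$
\mathscr W(\Gamma r)\le\mathscr W_V(\Gamma r)+CK^{-1/4}\sqrt d+o(\sqrt d),
$$
where $C$ does not depend on $K$. In view of (7.1), it suffices to prove, for each fixed $K$, that
$$
\mathscr W_V(s_+)-\mathscr W_V(s_-)=o(\sqrt d),\qquad s_+:=\Gamma r,\quad s_-:=r/(\ell\Gamma)^3.\tag{7.2}
$$

Let $g$ be standard normal in $V$. Define
$$
F_\rho(g):=\max_{v\in\Pi\mathcal K}\Big[\langle g,v\rangle-\frac\rho2\|v\|^2\Big],\qquad\rho_-:=\frac{\sqrt d}{\ell s_+^2},\qquad\rho_+:=\frac{2\ell\sqrt d}{s_-^2}.
$$
Clearly $\mathbb EF_{\rho_-}\ge\mathscr W_V(s_+)-o(\sqrt d)$. At $\rho_+$, the maximizer has norm at most $s_-$ unless $\max_v\langle g,v\rangle>\ell\sqrt d$. Hence $\mathbb EF_{\rho_+}\le\mathscr W_V(s_-)+o(1)$.

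The maximizer equals $\nabla F_\rho(g)$, and $\partial_\rho F_\rho=-\frac12\|\nabla F_\rho\|^2$. Since $\log(\rho_+/\rho_-)\le C\ell^{1/4}$, the claim (7.2) follows by integrating the next lemma.

### 7.4. Proposition 5.2: The Role of Convexity and Invariance

**Lemma 7.2 (Small Gradient).** *For $\rho\in[\rho_-,\rho_+]$, we have $\rho\,\mathbb E\|\nabla F_\rho(g)\|^2\le C\sqrt{d/\ell}$.*

We show that little weight sits at the low levels of the Hermite expansion, as in the theory of superconcentration [Cha14]. Graph expansions of invariant tensors are classical; see [KMW24] for a recent account.

*Proof.* Note that $\rho=d^{\kappa-1/2+o(1)}\ge1$. The function $F_\rho$ is convex and invariant, and its gradient is the projection of $g/\rho$ onto $\Pi\mathcal K$. Its Hessian $\mathsf H$ therefore satisfies
$$
0\preceq\mathsf H\preceq\rho^{-1}\mathrm{Id},\qquad\mathbb E\operatorname{tr}\mathsf H=\mathbb E\langle g,\nabla F_\rho\rangle\le C\sqrt d .\tag{7.3}
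$$

**Step 1: The high levels.** Let $\mathrm{He}_j$ be the Hermite tensors, and put $T_j:=\mathbb E[F_\rho(g)\,\mathrm{He}_j(g)]\in V^{\otimes j}$. Then $T_1=0$ by symmetry, and $T_j=\mathbb E[\mathsf H\otimes\mathrm{He}_{j-2}]$ for $j\ge2$. Parseval's identity gives
$$
\mathbb E\|\nabla F_\rho\|^2=\sum_{j\ge2}\frac{\|T_j\|^2}{(j-1)!},\qquad\sum_{j\ge2}\frac{\|T_j\|^2}{(j-2)!}=\mathbb E\operatorname{tr}\mathsf H^2\le\frac{C\sqrt d}\rho .
$$
With $L:=\lceil\sqrt\ell\rceil$, it follows that
$$
\rho\,\mathbb E\|\nabla F_\rho\|^2\le\rho\sum_{j=2}^L\|T_j\|^2+C\sqrt d/L .
$$
We claim that $\|T_j\|^2\le d^{-k+o(1)}$, uniformly for $j\le L$. Because $\kappa<k+1$, the claim bounds the first term by $d^{1/2-c}$, which proves the lemma.

**Step 2: Expansion in graphs.** The decomposition of $V$ splits $T_j$ into at most $C^L=d^{o(1)}$ blocks. Each block $T$ is an $O(d)$-invariant tensor with $M\le KL$ indices. The indices form $j$ groups, each of size at least $k+1$, and $T$ is traceless within each group.

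For a perfect matching $\pi$ of the indices, let $e_\pi$ be the product of Kronecker deltas along $\pi$, scaled to unit norm. By Fact A.6, these tensors span a space that contains $T$. There are at most $M^M=d^{o(1)}$ of them, and distinct ones have inner product in $[0,1/d]$. Hence
$$
\|T\|^2\le2\sum_\pi\langle T,e_\pi\rangle^2 .
$$
It remains to prove that $|\langle T,e_\pi\rangle|\le d^{-k/2+o(1)}$.

View $\pi$ as a multigraph on the $j$ groups. If it has a loop, then $\langle T,e_\pi\rangle=0$. Otherwise, Fact A.7 provides two vertices such that every cut separating them has at least $k+1$ edges. Call them $1$ and $2$.

**Step 3: Placing the Hessian at these two vertices.** If $j>2$, write $g=(g_3+\dots+g_j)/\sqrt{j-2}$ with independent standard normal $g_i\in V$. Form the matrix
$$
Y:=e_\pi(\cdot,\cdot,g_3,\dots,g_j),
$$
where each argument is projected onto its summand of $V$. If $j=2$, the matrix $Y$ is deterministic. Since $\mathbb E[g_3\otimes\dots\otimes g_j\mid g]=(j-2)^{-(j-2)/2}\mathrm{He}_{j-2}(g)$ and $\mathsf H\succeq0$,
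$$
|\langle T,e_\pi\rangle|\le L^L\,\big|\mathbb E\langle\mathsf H,Y\rangle\big|\le L^L\,\mathbb E\big[\operatorname{tr}\mathsf H\cdot\|Y\|_{\rm op}\big].
$$
We have $\operatorname{tr}\mathsf H\le\dim V\le d^{K+1}$ everywhere. By Hölder's inequality and (7.3), the last expectation is at most $C\sqrt d\,(\mathbb E\|Y\|_{\rm op}^\ell)^{1/\ell}$.

Flatten $e_\pi$ across a cut with $h$ edges. The result is $d^{-h/2}$ times a partial isometry. Thus every flattening that separates $1$ from $2$ has operator norm at most $d^{-(k+1)/2}$. Its rank is at most $d^{KL}$, so its Schatten $\ell$-norm is larger by a factor of at most $e^{KL}$. Fact A.5 gives
$$
(\mathbb E\|Y\|_{\rm op}^\ell)^{1/\ell}\le(C\sqrt\ell)^Le^{KL}\,d^{-(k+1)/2}.
$$
All the prefactors are $\exp(O(\sqrt\ell\log\ell))=d^{o(1)}$. The claim follows. ∎

## 8. Theorem I: Replacing Most of the Samples

This section proves Theorem I(a). We may assume that $\Lambda\ge\ell^3$.

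### 8.1. Passing to Polynomial Features

Set
$$
t:=(\log\ell)^{-1/2},\qquad q:=\lceil(\log\ell)^2\rceil,\qquad\Upsilon:=\Gamma^{1/(4q)} .
$$
Both $e^{tq}$ and $\Upsilon$ exceed every fixed power of $\ell$, while $C^q=\Gamma^{o(1)}$. Let $S$ be a polynomial of degree at most $2q$. Hypercontractivity with exponent $8\Upsilon$ gives the first bound below, and Cauchy–Schwarz then gives the second:
$$
\gamma\{|S|>\sqrt\Gamma\,\|S\|\}\le e^{-8\Upsilon};\qquad\mathbb E\,S^2\mathbf 1\{|S|>\Gamma\}\le e^{-3\Upsilon}\quad\text{if }\|S\|\le C.\tag{8.1}
$$

Smooth each neuron with the Ornstein–Uhlenbeck semigroup:
$$
\psi_\theta(x):=\mathbb E_{z\sim\gamma}\,\varphi_\theta\big(e^{-t}x+\sqrt{1-e^{-2t}}\,z\big).
$$
This is a mixture of neurons whose mean weight is at most one, so $\psi_\theta\in\mathcal K$. Let $p_\theta$ be the projection of $\psi_\theta$ onto the polynomials of degree at most $q$, and let $\widehat p_\theta:=p_\theta\mathbf 1\{|p_\theta|\le\Gamma\}$. The Hermite expansion shows that
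$$
\|\varphi_\theta-\psi_\theta\|\le\sqrt t,\qquad\|\psi_\theta-p_\theta\|\le e^{-tq}.
$$
The functions $\psi_\mu$, $p_\mu$, and $\psi_\mu-p_\mu$ all have norm at most $\|f_\mu\|$. Finally, $\nabla p_\theta=p'_\theta\,w$ for a polynomial $p'_\theta$ with $\|p'_\theta\|\le1$.

**Lemma 8.1 (Truncation).** *With high probability, every probability measure $\mu$ on $\mathcal N$ satisfies*
$$
\|\psi_\mu(X)-\widehat p_\mu(X)\|_1\le n\|f_\mu\|+\ell e^{-tq}\sqrt{nd}.
$$

*Proof.* Let $u_\theta:=\operatorname{clip}_\ell\psi_\theta-\widehat p_\theta$. We have $|\psi_\theta-\operatorname{clip}_\ell\psi_\theta|\le|\psi_\theta-\psi_\theta^\circ|$ pointwise. By Lemma 6.1, the clipping costs at most $1/n$ in $L^2(\gamma)$ and at most $Cd$ in $\ell_1$ on the data. With (8.1), we obtain
$$
|u_\theta|\le2\Gamma,\qquad\|u_\theta\|\le2e^{-tq},\qquad\|u_\mu\|\le\|f_\mu\|+2/n .
$$
Apply Fact A.4 and Markov's inequality. ∎

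### 8.2. Smoothing the Maximum

Fix $I\subset[n]$, and let $J:=I^c$. We do not replace the samples in $J$. Condition on them, and assume that $\|X_J\|_{\rm op}\le3\sqrt n$. For $\theta=(\sigma,w,b)$, define
$$
\Phi_\theta:=\Big(\varphi_\theta,\ \ ww^*-\tfrac{\|w\|^2}d\mathrm{Id},\ \ n^{-1/2}\psi_\theta(X_J)\Big).
$$
This map satisfies the hypothesis of Lemma 7.1. When $\|\Phi_\mu\|$ is small, the network is small, its neurons have no preferred direction, and it nearly vanishes on the samples in $J$.

Set $\beta:=\ell^2\sqrt d$ and $\rho:=\Gamma^4\sqrt d/r^2$. For $H:\mathcal N\to\mathbb R$, define
$$
\Psi(H):=\max_\mu\Big[H_\mu+\frac1\beta\operatorname{Ent}(\mu)-\frac\rho2\|\Phi_\mu\|^2\Big].
$$
Here $\mu$ ranges over the probability measures on $\mathcal N$, and $\operatorname{Ent}$ is the Shannon entropy. The entropy term lies between $0$ and $C\sqrt d/\ell$.

Introduce the Gaussian field $Y_\theta:=G(p_\theta)$, and write $\Psi(H;s):=\mathbb E\,\Psi(H+\sqrt s\,Y)$. We call $H$ *tame* if it is odd in $\sigma$ and
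$$
H_\mu\le\Lambda^2\big(\sqrt n\,\|\Phi_\mu\|+\sqrt d\big)\quad\text{for all }\mu .
$$

**Lemma 8.2 (Properties of the Smoothed Maximum).** *Let $s\in[0,1]$.*

1. *If $H$ is tame, the maximizer $\mu$ for $H+\sqrt s\,Y$ satisfies $\mathbb E\|\Phi_\mu\|^2\le r^2/\Gamma^3$.*
2. *We have $\Psi(0;s)\ge\sqrt s\,\omega-o(\sqrt d)$, uniformly in $I$ and $X_J$.*

*Proof.* (1) Move the uniform measure on $\Theta$ to $\mathcal N$. The result annihilates odd functions and has $\|\Phi\|\le Cn^{-3}$. So the maximum is at least $-1$, and
$$
\frac\rho2\|\Phi_\mu\|^2\le\Lambda^2\big(\sqrt n\,\|\Phi_\mu\|+\sqrt d\big)+\max_\theta|Y_\theta|+\sqrt d .
$$
Since $\mathbb E\max|Y_\theta|\le C\sqrt d$, it follows that $\mathbb E\|\Phi_\mu\|^2\le C\Lambda^4r^2/\Gamma^4$.

(2) Apply Lemma 7.1 with $\Pi f_\mu=p_\mu$ and $\mathcal M=\{\mu:\|f_\mu\|\le r/\Gamma^3\}$. We have $\|\varphi_\theta-p_\theta\|=o(1)$ uniformly, so Fact A.1(i) and Proposition 5.2 give
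$$
\mathbb E\sup\{Y_\mu:\|\Phi_\mu\|\le\ell^3r/\Gamma^3\}\ge\mathscr W(r/\Gamma^3)-o(\sqrt d)\ge\omega-o(\sqrt d).
$$
Moving these measures to $\mathcal N$ has a negligible effect. The penalty that they incur is $O(\ell^6\sqrt d/\Gamma^2)$. ∎

### 8.3. Comparison Principle for One Sample

**Lemma 8.3 (Exchange).** *Let $H$ be tame, $s\in[0,1]$, and $|a|\le\Lambda/\sqrt n$. With probability at least $1-e^{-\Upsilon}$ over $x\sim\gamma$,*
$$
\Psi\big(H+a\,\widehat p(x);\,s\big)\ \ge\ \Psi(H;\,s+a^2)-\frac{\sqrt d}{n\ell}.\tag{8.2}
$$
*Here $\widehat p(x)$ denotes the function $\theta\mapsto\widehat p_\theta(x)$.*

*Proof.* Condition on $Y$, and let $\mu$ be the maximizer for $H':=H+\sqrt s\,Y$. The first-order condition at $\mu$ shows that, for every $V:\mathcal N\to\mathbb R$,
$$
\Psi(H'+V)-\Psi(H')=\max_\nu\Big[V_\nu-\frac1\beta\mathrm{KL}(\nu\,\|\,\mu)-\frac\rho2\|\Phi_\nu-\Phi_\mu\|^2\Big].\tag{8.3}
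$$

**Step 1: The linear response.** On the mean-zero functions in $L^2(\mu)$, define
$$
Uh:=\int h(\theta)\,\Phi_\theta\,d\mu,\qquad B:=(\mathrm{Id}+\beta\rho\,U^*U)^{-1}.
$$
Then $0\preceq B\preceq\mathrm{Id}$ and $\|B^{-1}\|_{\rm op}\le n^2$. Extend $B$ by zero on the constants.

Let $h_\theta(x):=(Bp(x))(\theta)$ and $Q(x):=\langle p(x),Bp(x)\rangle_\mu$. Applied to the vector-valued function $\Phi$, the operator $B$ gives
$$
(B\Phi)_\theta=(\mathrm{Id}+\beta\rho\,UU^*)^{-1}(\Phi_\theta-\Phi_\mu),
$$
which has norm at most $C$ for every $\theta$. Now $p_\theta$ is the image of $\Phi_\theta$ under a fixed linear contraction. Therefore each $h_\theta$ is a polynomial of degree at most $q$ with $\|h_\theta\|\le C$.

**Step 2: A Gaussian sample.** Let $Y'$ be an independent copy of $Y$, and let $\eta:=BY'$. Each $\eta(\theta)$ is centered normal with variance $\|h_\theta\|^2\le C$.

Take $V=aY'$ in (8.3). Bound the penalty using $-\frac\rho2\|u\|^2\le-\langle z,u\rangle+\|z\|^2/(2\rho)$ with $z:=a\beta\rho\,U\eta$. The Gibbs variational formula then gives
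$$
\Psi(H'+aY')-\Psi(H')\le aY'_\mu+\frac1\beta\log\int e^{\beta a\eta}\,d\mu+\frac{a^2\beta^2\rho}2\|U\eta\|^2 .
$$
Use $\log u\le u-1$, and average over $Y'$. The fields $Y'$ and $p(x)$ have the same second moments, so $\mathbb E\langle\eta,B^{-1}\eta\rangle_\mu=\mathbb E_xQ$. Since $\beta|a|\le d^{-c}$,
$$
\mathbb E_{Y'}\Psi(H'+aY')-\Psi(H')\le\tfrac12\beta a^2\,\mathbb E_xQ+C\beta^3a^4 .\tag{8.4}
$$

**Step 3: A true sample.** Fix $x$, and write $h=h(x)$. Let $\widetilde h$ be $h\mathbf 1\{|h|\le\Gamma\}$ minus its $\mu$-mean. Since $2\beta|a|\Gamma\le d^{-c}$, we may test (8.3) with $\nu:=(1+\beta a\widetilde h)\mu$. We have
$$
\mathrm{KL}(\nu\,\|\,\mu)\le\tfrac12\beta^2a^2\|\widetilde h\|_\mu^2+C(\beta|a|\Gamma)^3,
$$
$$
\langle p(x),\widetilde h\rangle_\mu-\tfrac12\langle\widetilde h,B^{-1}\widetilde h\rangle_\mu=\tfrac12Q(x)-\tfrac12\langle h-\widetilde h,B^{-1}(h-\widetilde h)\rangle_\mu .
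$$
Consequently,
$$
\Psi(H'+a\widehat p(x))-\Psi(H')\ge a\,p_\mu(x)+\tfrac12\beta a^2Q(x)-C\beta^2|a|^3\Gamma^3-\Delta(x),\tag{8.5}
$$
where the two truncations are charged to
$$
\Delta(x):=n^2\int\Big[h_\theta(x)^2\mathbf 1\{|h_\theta(x)|>\Gamma\}+p_\theta(x)^2\mathbf 1\{|p_\theta(x)|>\Gamma\}\Big]d\mu .
$$
By (8.1), $\mathbb E_x\Delta\le2n^2e^{-3\Upsilon}$.

**Step 4: Concentration of $Q$.** Let $M:=\int ww^*d\mu$, so that $\|M\|_{\rm op}\le1/d+\|\Phi_\mu\|$. For a unit vector $v$, Hölder's inequality gives
$$
|v\cdot\nabla Q(x)|=2\Big|\int h_\theta(x)\,p'_\theta(x)\,(v\cdot w)\,d\mu\Big|\le2\,\|p(x)\|_{L^2(\mu)}\,\|p'(x)\|_{L^4(\mu)}\,\|M\|_{\rm op}^{1/4}.
$$
The Poincaré inequality and hypercontractivity yield $\operatorname{Var}_xQ\le C^q\|M\|_{\rm op}^{1/2}$.

**Step 5: Conclusion.** Subtract (8.4) from (8.5), and average over $Y$. The deterministic errors are at most $d^{-c}\sqrt d/n$. The main term is
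$$
S(x):=\mathbb E_Y\big[a\,p_\mu(x)+\tfrac12\beta a^2(Q(x)-\mathbb E_xQ)\big],
$$
a polynomial of degree at most $2q$. By Step 4 and Lemma 8.2(1),
$$
\|S\|\le\frac{\sqrt d}n\big(\Lambda\Gamma^{-3/2}+d^{-c}\big)\le\frac{\sqrt d}{n\Gamma}.
$$
By (8.1), $|S(x)|\le\sqrt d/(n\sqrt\Gamma)$ except with probability $e^{-8\Upsilon}$. By Markov's inequality, $\mathbb E_Y\Delta(x)\le n^{-2}$ except with probability $e^{-2\Upsilon}$. Together, these bounds give (8.2). ∎

### 8.4. Proof of Theorem I(a)

Consider all pairs $(I,a)$ in which $a\in n^{-2}\mathbb Z^n$ is supported on $I$, with $\|a\|\le1$ and $\|a\|_\infty\le\Lambda/\sqrt n$. There are at most $e^{Cn\ell}$ such pairs.

For each pair, start from $H=0$ and $s=\|a\|^2$, and visit the indices $i\in I$ in increasing order. If
$$
\Psi\big(H+a_i\widehat p(x_i);\,s-a_i^2\big)\ge\Psi(H;s)-\frac{\sqrt d}{n\ell},
$$
then *accept* $i$, and replace $(H,s)$ by $(H+a_i\widehat p(x_i),\,s-a_i^2)$. Otherwise, *skip* $i$.

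**Few samples are skipped.** The state before step $i$ depends only on $X_J$ and the earlier samples. By Lemma 8.3, a skip from a tame state has conditional probability at most $e^{-\Upsilon}$. The probability of $n/\sqrt\Upsilon$ or more such skips is therefore at most $2^ne^{-n\sqrt\Upsilon}$. Since $\sqrt\Upsilon\gg\ell$, we can take a union bound over all pairs.

Work from now on within the events in (6.1), Lemma 6.2, and Lemma 8.1. Then every state is tame, because
$$
H_\mu\le\|\psi_\mu(X)\|+\frac\Lambda{\sqrt n}\|\psi_\mu(X)-\widehat p_\mu(X)\|_1\le\Lambda^2\big(\sqrt n\,\|f_\mu\|+\sqrt d\big).
$$
Hence, with high probability, every pair has fewer than $n/\sqrt\Upsilon$ skips.

**The test function.** Let $\alpha$ and $I$ satisfy (3.2). Round $\alpha_I$ toward zero to obtain $a$, so that $\|\alpha_I-a\|\le1/n$. Let $A$ be the set of accepted indices, and let $(H,s)$ be the final state. Then $s=\|a_{I\setminus A}\|^2\le\Lambda^2/\sqrt\Upsilon$.

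Sum the inequalities for the accepted steps, and apply Lemma 8.2(2):
$$
\Psi(H)\ge\Psi(H;s)-C\sqrt{sd}\ge\Psi(0;\|a\|^2)-o(\sqrt d)\ge\omega-o(\sqrt d).
$$
Let $\mu$ be the maximizer for $H$. Then $H_\mu\ge\omega-o(\sqrt d)$. Lemma 8.2(1), with no Gaussian term, gives $\sqrt n\,\|\Phi_\mu\|\le\sqrt d/\Gamma^{3/2}$. Since $\psi_\mu\in\mathcal K$,
$$
N(\alpha)\ge\alpha\cdot\psi_\mu(X)=H_\mu+a_A\cdot(\psi_\mu-\widehat p_\mu)(X)+(\alpha_I-a_A)\cdot\psi_\mu(X)+\alpha_J\cdot\psi_\mu(X).
$$

We bound the magnitudes of the last three terms.

- By Lemma 8.1, the first is at most $\Lambda\sqrt n\,\|\Phi_\mu\|+\Lambda\ell e^{-tq}\sqrt d$.
- By Lemma 6.2, the second is at most $C(\sqrt s+1/n)\,\ell^3\sqrt d$.
- By the definition of $\Phi$, the third is at most $\Lambda\sqrt n\,\|\Phi_\mu\|$.

Each bound is $o(\sqrt d)$, uniformly in $\alpha$. ∎

## 9. Theorem I: Correlation with the Noise

This section proves Proposition 5.3. Write $H(f):=n^{-1/2}\,\varepsilon\cdot f(X)$, and set
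$$
m:=\lceil n/(d\Gamma)\rceil,\qquad b:=2\ell^2/\sqrt m .
$$
Note that $\ell^4r\ll b\ll\Gamma r$. Abbreviate $\widehat g:=\operatorname{clip}_bg$.

Let $\mathcal G$ be the deterministic set of averages $g$ of $m$ elements of $\mathcal D$ that satisfy $\|g-\widehat g\|\le\ell^4r$. Then $\log|\mathcal G|\le Cmd\ell$.

### 9.1. Proposition 5.3: Discretization

Assume that $\|\varepsilon\|_\infty\le\ell$ and that the conclusions of Lemmas 6.1 and 6.2 hold. Let $f\in\mathcal K$ satisfy $\|f(X)\|_\infty\le\ell^3r$. Then $\|f^\circ\|\le C\ell^3r$.

Draw $g$ as in Lemma 6.1. We have $\mathbb EH(g)=H(f^\circ)$ and $|H(g)|\le n$. So some outcome satisfies both (6.2) and $H(g)\ge H(f^\circ)-1$.

Wherever $|g-f^\circ|\le b/2$, we have $|g-\widehat g|\le|f^\circ|$. Hence $g\in\mathcal G$. On the data, we also have $|f|\le b/2$, so $|g-\widehat g|\le|f^\circ-f|$ there. The $\ell_1$ bound in Lemma 6.1 now gives
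$$
H(f)\le Z+1+\frac{C\ell d}{\sqrt n}=Z+o(\sqrt d),\qquad\text{where}\quad Z:=\max_{g\in\mathcal G}H(\widehat g).
$$
The Efron–Stein inequality gives $\operatorname{Var}Z\le Cb^2=o(1)$. It remains to bound $\mathbb EZ$.

### 9.2. Proposition 5.3: Exchanging the Samples

Here we use the Lindeberg argument with a soft maximum, as in [OT18]. Let
$$
\lambda:=m\ell^2\sqrt d,\qquad F(v):=\frac1\lambda\log\sum_{g\in\mathcal G}e^{\lambda v_g}.
$$
The function $F$ is within $C\sqrt d/\ell$ of the maximum, and $\lambda b/\sqrt n=o(1)$.

One at a time, replace each vector $n^{-1/2}\varepsilon_i(\widehat g(x_i))_{g}$ by an independent copy of $n^{-1/2}\tau(G(\widehat g))_g$. The two vectors are centered and have the same covariance. All their coordinates are subgaussian with constant $Cb/\sqrt n$.

Let $u$ be either vector, and let $v$ be the sum of the other $n-1$ vectors. Let $\pi_g(v)$ be the Gibbs weights, proportional to $e^{\lambda v_g}$, and put $\bar u:=\sum_g\pi_g(v)u_g$. Jensen's inequality gives $\pi_g(v+su)\le\pi_g(v)e^{\lambda s(u_g-\bar u)}$. So, for $0\le s\le1$,
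$$
\mathbb E\big|\partial_s^3F(v+su)\big|\le8\lambda^2\,\mathbb E\sum_g\pi_g(v)\,e^{\lambda s(u_g-\bar u)}|u_g|^3\le C\lambda^2b^3n^{-3/2}.
$$
By Taylor's theorem, the $n$ exchanges cost at most $C\lambda^2b^3/\sqrt n\le C\ell^{10}\sqrt{d/\Gamma}$. Hence
$$
\mathbb EZ\le\tau\,\mathbb E\max_{g\in\mathcal G}G(\widehat g)+o(\sqrt d).
$$

### 9.3. Proposition 5.3: Finding the Local Width

For $g\in\mathcal G$, undo the clipping of its neurons. This produces $f_g\in\mathcal K$ with $\|f_g-\widehat g\|\le2\ell^4r$, and so $\|f_g\|\le\Gamma r$. Therefore
$$
\mathbb E\max_{g\in\mathcal G}G(\widehat g)\le\mathscr W(\Gamma r)+C\ell^4r\sqrt{md\ell}=\omega+o(\sqrt d),
$$
by Proposition 5.2. This proves Proposition 5.3 and completes the proof of Theorem I. ∎

# Part IV. Back Matter

## Appendix A. Standard Tools

**Fact A.1 (Gaussian Suprema [LT91]).** Let $G$ be isonormal on a Hilbert space. Let $T$ be a compact subset of the ball of radius $\eta$.

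(i) If $\eta\le C$ and $T$ is a $C$-Lipschitz image of a subset of the ball of radius $C$ in $\mathbb R^{Cd}$, then Dudley's bound gives $\mathbb E\sup_T|G|\le C'\sqrt{\eta d}$.

(ii) For a bounded function $c$ on $T$, the variable $\sup_{v\in T}[G(v)+c(v)]$ is subgaussian about its mean with variance proxy $\eta^2$.

(iii) (Dual Sudakov inequality.) The unit ball has an $s$-net in the seminorm $\sup_{v\in T}|\langle\cdot,v\rangle|$ with at most $\exp\big(C(\mathbb E\sup_T|G|)^2/s^2\big)$ points.

**Fact A.2 (Hypercontractivity and Poincaré [LT91, BLM13]).** A polynomial $S$ of degree $j$ in Gaussian variables, with values in a Hilbert space, satisfies $\|S\|_{L^p}\le(p-1)^{j/2}\|S\|_{L^2}$ for $p\ge2$. A real polynomial in standard normal variables satisfies $\operatorname{Var}S\le\mathbb E\|\nabla S\|^2$.

**Fact A.3 (Gaussian Matrices [DS01]).** For $s\le d$, the singular values of an $s\times d$ standard normal matrix lie within $\sqrt s+u$ of $\sqrt d$, except with probability $2e^{-u^2/2}$.

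**Fact A.4 (Symmetrization, Contraction, and Bernstein [BLM13]).** Let $\mathcal U$ be a finite set of functions with $|u|\le b$ and $\|u\|\le\eta$. Then
$$
\mathbb E\sup_{u\in\operatorname{conv}\mathcal U}\Big|\,\|u(X)\|_1-n\|u\|_{L^1(\gamma)}\Big|\le C\Big(\eta\sqrt{n\log2|\mathcal U|}+b\log2|\mathcal U|\Big).
$$

**Fact A.5 (Iterated Noncommutative Khintchine Inequality [HP93, Pis03]).** Let $S$ be a $j$-linear form on Euclidean spaces, and let $g_3,\dots,g_j$ be independent standard normal vectors. For $p\ge2$, the Schatten norms satisfy
$$
\big(\mathbb E\|S(\cdot,\cdot,g_3,\dots,g_j)\|_{S_p}^p\big)^{1/p}\le(C\sqrt p)^{j-2}\max_A\|S_A\|_{S_p}.
$$
Here $A\subset[j]$ contains $1$ but not $2$, and $S_A$ is the flattening whose rows are indexed by the arguments in $A$.

**Fact A.6 (Orthogonal Invariants [Wey39]).** The $O(d)$-invariant tensors in $(\mathbb R^d)^{\otimes M}$ are spanned by the products of Kronecker deltas along perfect matchings of the $M$ indices.

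**Fact A.7 (Pendant Pairs [GH61]).** Every loopless multigraph with at least two vertices has distinct vertices $u,v$ such that each cut separating them has at least $\deg v$ edges. One may take $v$ to be a leaf of a Gomory–Hu tree and $u$ its neighbor.
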